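# Moduli spaces of Gorenstein singularities of positive volume

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. The canonical principal part
2. Isomorphisms and families of constant volume
3. Moduli spaces of principal parts
4. Moduli spaces with respect to contact equivalence

## Introduction

Greuel, Hertling and Pfister [GHP] proposed to classify isolated singularities by moduli spaces instead of normal forms. They carried this out for semiquasihomogeneous hypersurface singularities with given weights and a given principal part. For contact equivalence, that is isomorphism of space germs, they obtained a coarse moduli space after fixing the Hilbert function of the Tjurina algebra. For right equivalence, Hertling [He] later treated all isolated hypersurface singularities by means of the Gauss–Manin connection. Contact equivalence is well understood for plane branches (cf. [LP], [HH]). In higher dimension we know of no construction which does without prescribed weights and a prescribed principal part.

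In this article we construct moduli spaces with respect to contact equivalence for **all isolated Gorenstein singularities which are not log canonical**, in every dimension $n\ge2$ and every embedding dimension. For $n=2$ the only Gorenstein singularities left out are the rational double points, the simple elliptic singularities and the cusps. For arbitrary $n$ the class contains every isolated complete intersection $f_1=\dots=f_k=0$ in $\mathbb C^{n+k}$ with $\sum\operatorname{ord}f_i>n+k$.

We fix two numerical invariants. One is the volume of the singularity ([Wa], [BFF], [Zh]). The other is a sequence of integers $\delta$, which in the semiquasihomogeneous case is determined by the Hilbert function of the Tjurina algebra. The main result is that the singularities with given volume and given $\delta$ have a separated coarse moduli space. It is a union of quasiprojective open subsets, and the complete intersections with bounded Tjurina number form one such subset. The families are arbitrary flat families over weakly normal base spaces in which the two invariants are constant. No simultaneous resolution is assumed. The precise statement is Theorem 1.5.

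The starting point, in §1, is that each of these singularities has a canonical principal part. It comes from the log canonical model of Odaka and Xu [OX]. In general it is reducible and its singularities are not isolated, but it is a cone over a stable pair in the sense of Kollár, Shepherd-Barron and Alexeev. Analogous degenerations of log terminal and log canonical singularities appear in [LX] and [Mo].

In §2 we prove that the principal part varies flatly, in high degrees, as soon as the volume is constant. Semicontinuity of plurigenera goes back to Ishii [Is], and families of surface singularities of constant volume were studied by Okuma [Ok]. Our intersection argument is a local version of Kollár's numerical criteria in [Ko3], Chapter 5.

In §3 we classify the principal parts, a task which [GHP] leaves aside. Here we use the projective moduli space of stable pairs ([Ko3], [KP]); the passage from cones to pairs is close to [AH]. In §4 we treat the terms of higher order. As in [GHP] this is a problem about a unipotent group. We use cross sections of the kind known from [CG] and [GP] (see also [BDHK]), and we then cut out the moduli space by means of versal deformations.

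## 1 The canonical principal part

A **variety** is a reduced separated scheme of finite type over $\mathbb C$. For the notions log canonical (lc), klt, plt and semi log canonical (slc), and for adjunction and its inversion, we refer to [Ko2].

We use three facts about seminormality (cf. [GT]). A morphism from a seminormal variety lifts to the seminormalization of its target. If $Y'\to Y$ is a proper surjection of varieties and $Y$ is seminormal, then a morphism on $Y'$ which is constant on the fibres descends to $Y$. The corresponding statements hold for weakly normal complex spaces, and a variety is seminormal if and only if its complex space is weakly normal.

A **singularity** is an isolated Gorenstein singularity $(X,0)$ of a fixed dimension $n\ge2$. It is normal. By [Ar1] it has an algebraic representative, unique up to étale neighbourhoods, and formally isomorphic singularities are isomorphic. We take $X$ affine and smooth outside $0$, with a generator $\omega$ of $\omega_X$.

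**Theorem 1.1** ([OX]) *Let $X$ be a normal variety and $D$ a reduced divisor such that $K_X+D$ is $\mathbb Q$-Cartier. There is a unique projective birational morphism $\pi:Y\to X$ with the following property. If $D_Y$ is the sum of the strict transform of $D$ and all exceptional prime divisors, then $(Y,D_Y)$ is lc and $K_Y+D_Y$ is $\pi$-ample.*

This is the **log canonical model**. It commutes with étale base change and is an isomorphism over the lc locus. For a singularity $X$ and $D=0$ write
$$K_Y+\sum E_i=\pi^*K_X-P,\qquad P=\sum b_iE_i,\quad b_i\in\mathbb Z .$$
The divisor $-P$ is $\pi$-ample. By the negativity lemma ([KM], 3.39), either $X$ is lc and $P=0$, or all $b_i$ are positive and $\operatorname{Supp}P=\pi^{-1}(0)$. The **volume** is
$$\operatorname{vol}(X)=(-P)^{n-1}\cdot P .$$
It is positive if and only if $X$ is not lc, which we now assume.

Put $b=\operatorname{lcm}(b_i)$. The **canonical filtration** and its Rees algebra are
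$$\mathfrak a_j=\{g\in\mathcal O_X\mid \operatorname{ord}_{E_i}g\ge jb_i/b\text{ for all }i\},\qquad \mathcal R=\bigoplus_{j\in\mathbb Z}\mathfrak a_jt^{-j},\qquad \deg t=-1 .$$
We call $R=\mathcal R/t\mathcal R=\bigoplus\mathfrak a_j/\mathfrak a_{j+1}$ the **principal part** of $X$. Let
$$T=\operatorname{Spec}_Y\bigoplus_{j\in\mathbb Z}\mathcal O_Y(\lfloor -jP/b\rfloor)\,t^{-j}.\tag{1}$$
Then $\mathcal R=\Gamma(T,\mathcal O_T)$. Since $-P$ is ample, $\mathcal R$ is finitely generated and $T=\operatorname{Spec}\mathcal R\setminus V(\mathcal R_{>0})$. We write $T_k\subset T$ for the subscheme $t^k=0$, and $C=T_1$.

**Lemma 1.2** *Let $(Y,D)$ be any lc pair with $D$ reduced. Let $P=\sum b_iD_i$ be $\mathbb Q$-Cartier, where the $D_i$ are some components of $D$ and the $b_i>0$ divide $b$. Define $q:T\to Y$ by (1), and let $D_T$ be the reduced preimage of $D$.*

1. *If $rP$ is Cartier, $T$ is the normalization in $\mathbb C(Y)(t)$ of the $\mathbb C^*$-bundle $\operatorname{Spec}_Y\bigoplus_k\mathcal O(-krP)t^{-krb}$.*
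2. *The divisor $\operatorname{div}t=\frac1bq^*P$ is reduced.*
3. *The pair $(T,D_T)$ is lc, and $\operatorname{div}(\eta\wedge dt/t)+D_T=q^*(\operatorname{div}\eta+D)$ for every rational top form $\eta\neq0$ on $Y$.*

**Proof**: The normalization is graded, and $gt^{-j}$ belongs to it if and only if its $rb$-th power is a function on the bundle. This gives 1.

Locally $rP=\operatorname{div}p$, and $u=pt^{-rb}$ is a unit on $T$. With $Y'=\{u=1\}$, the action defines an étale surjection $\mathbb C^*\times Y'\to T$. The variety $Y'$ is the normalization of the cover $t^{rb}=p$ of $Y$. It is unramified outside $P$ and has ramification index $b/b_i$ along $D_i$. This gives 2.

The form $\eta\wedge dt/t$ is a constant multiple of $\eta\wedge du/u$. Hence 3 follows from the Hurwitz formula and [KM], 5.20. ∎

Let $R$ be a finitely generated nonnegatively graded algebra with $R_0=\mathbb C$. We call $C=\operatorname{Spec}R\setminus\{0\}$ a **stable cone** if it is connected, Gorenstein and slc, and if some positive power of $\omega_C$ has a homogeneous generator of negative degree.

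**Proposition 1.3** *For a singularity of positive volume, $C=T_1$ is a stable cone. The sheaf $\omega_C$ has a generator of degree $-b$.*

**Proof**: By Lemma 1.2 the pair $(T,C)$ is lc and $t^b\omega\wedge dt$ generates $\omega_T$. The complement $T\setminus C=(X\setminus0)\times\mathbb C^*$ is smooth and $C$ is Cartier. Therefore $T$ is klt, hence Cohen–Macaulay, hence Gorenstein. So $C$ is Gorenstein, and it is slc by adjunction. It is connected because $\pi^{-1}(0)$ is. The residue of $t^b\omega\wedge dt/t$ generates $\omega_C$. ∎

**Definition 1.4** For $k\ge1$ let $\delta_k(X)$ be the dimension of the space of $\mathbb C^*$-invariant vector fields $\xi$ on $T_k$ with $\xi(t)=0$ and $\xi(\mathcal O_{T_k})\subset t\mathcal O_{T_k}$. Put $\delta_0(X)=1$ if $X$ is quasihomogeneous, and $\delta_0(X)=0$ otherwise. The **type** of $X$ is the pair $(\operatorname{vol}(X),\delta(X))$, where $\delta=(\delta_k)_{k\ge0}$.

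A **family of type** $(v,\delta)$ over a complex space $S$ is a flat morphism $\mathcal X\to S$ with a section $\sigma$, such that each germ $(\mathcal X_s,\sigma(s))$ is a singularity of this type. Only the germ of $\mathcal X$ along $\sigma$ matters. Taking isomorphism classes we obtain a functor
$$\operatorname{Def}_{v,\delta}:\ \text{weakly normal complex spaces}\longrightarrow\text{sets}.$$
A **coarse moduli space** is a complex space $\mathcal M$ with a natural transformation $\operatorname{Def}_{v,\delta}\to\operatorname{Hom}(-,\mathcal M)$ which is bijective on the one point space and through which every natural transformation $\operatorname{Def}_{v,\delta}\to\operatorname{Hom}(-,\mathcal M')$ factors uniquely. An **algebraic family** is a flat morphism of finite type to a variety, with a section along which the fibres are singularities or smooth germs of dimension $n$.

**Theorem 1.5** *Let $n\ge2$, $v>0$ and $\delta$ be given.*

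1. *The functor $\operatorname{Def}_{v,\delta}$ has a coarse moduli space $\mathcal M_{v,\delta}$. It is a separated seminormal scheme, locally of finite type over $\mathbb C$.*
2. *In an algebraic family only finitely many types occur, each over a locally closed subset. The fibres of type $(v,\delta)$ lie in a quasiprojective open subset of $\mathcal M_{v,\delta}$.*
3. *For every $\tau$, the complete intersections with Tjurina number at most $\tau$ form a quasiprojective open subset of $\mathcal M_{v,\delta}$.*

The proof is given in §4. We first compare the type with the invariants of [GHP].

**Proposition 1.6** *Let $f\in\mathcal O=\mathbb C\{x_0,\dots,x_n\}$ be semiquasihomogeneous of degree $d$ for positive weights $w_i$ with $\gcd(w_i)=1$ and $d>\sum w_i$. Let $F^e\subset\mathcal O$ be the ideal of series of weighted order at least $e$. Then the canonical filtration of $X=\{f=0\}$ is induced by $F^\bullet$, we have $b=d-\sum w_i$ and $\operatorname{vol}(X)=b^nd/\prod w_i$, and*
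$$\delta_k(X)=c_k+\dim\mathcal O/\bigl(j(f)+\mathfrak mf+F^{d+k}\bigr)\qquad(k\ge1).$$
*Here $j(f)$ is the Jacobian ideal, and $c_k$ depends only on $k$, $d$ and the weights.*

**Proof**: Put $\tilde f=t^{-d}f(t^{w_0}x_0,\dots,t^{w_n}x_n)$. The weighted blow up of $X$ is the quotient of $\{\tilde f=0,\ x\ne0\}$ by $\mathbb C^*$. The divisor $t=0$ on this hypersurface is smooth and irreducible, and $\mathbb C^*$ acts on it generically freely. So the blow up, with its exceptional divisor $E$, is lc, and $P=(d-\sum w_i)E$. It is therefore the log canonical model. This gives the filtration, $b$ and the volume.

The ring $B=\mathbb C[x,t]/(\tilde f,t^k)$ has depth $n\ge2$, so $B=\Gamma(T_k,\mathcal O)$. Hence $\delta_k$ is the dimension of the kernel of
$$(\partial_i\tilde f):\ \bigoplus_i(tB)_{w_i}\longrightarrow(tB)_d=F^{d+1}/(\mathfrak mf+F^{d+k}).$$
The initial forms of the $\partial_if$ form a regular sequence, so the image is that of $j(f)\cap F^{d+1}$. The dimensions of the source, of the target and of $\mathcal O/(j(f)+F^{d+1})$ do not depend on $f$. The formula follows. ∎

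Let $\mu_e$ and $\tau_e$ be the dimensions of the Milnor and the Tjurina algebra modulo $F^e$. By Nakayama's lemma, $\dim\mathcal O/(j(f)+\mathfrak mf+F^e)=\min(\tau_e+1,\mu_e)$. Moreover, $X$ is quasihomogeneous if and only if $\mu_e=\tau_e$ for all $e$. So the Hilbert function $e\mapsto\tau_e$ determines $\delta$.

**Example**: For the principal part $x^3+y^3+z^7$ we have $b=4$ and $v=16/7$.

The singularity $x^2y^2z^2+x^8+y^8+z^8=0$ is not semiquasihomogeneous. The three faces of its Newton diagram give three curves of genus $3$ with $b_i=4$, any two of which meet in two points. Here $C$ is a cone over a reducible stable curve of genus $13$, and $v=96$.

## 2 Isomorphisms and families of constant volume

The low degrees of the principal part need not vary flatly, so we discard them. Call $N\ge1$ **admissible** for $X$ if $H^1(T,\mathcal O_T)_j=0$ for all $j\ge N$. Every large $N$ is admissible, by Serre vanishing on $Y$. For admissible $N$,
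$$\Gamma(T_k,\mathcal O)_j=\mathfrak a_j/\mathfrak a_{j+k}\qquad(j\ge N).\tag{2}$$
Let $A\subset\mathcal R$ be the $\mathbb C[t]$-subalgebra generated by the $\mathcal R_j$ with $j\ge N$, and put $A^{(k)}=A/t^kA$. This is a finitely generated graded algebra, flat over $\mathbb C[t]/(t^k)$, and
$$A^{(1)}=\mathbb C\oplus\bigoplus_{j\ge N}R_j .$$
We write $h(j)=\dim R_j$ for $j\ge N$.

**Lemma 2.1** *Let $N$ be admissible for $X$ and $X'$.*

1. *For $k\ge1$, $\delta_k(X)$ is the dimension of the space of $\mathbb C[t]$-derivations $A^{(k)}\to tA^{(k)}$ of degree $0$.*
2. *$X\cong X'$ if and only if $A^{(k)}\cong A'^{(k)}$ as graded $\mathbb C[t]$-algebras for all $k$.*

**Proof**: 1. The algebras $A$ and $\mathcal R$ agree after inverting any homogeneous element of degree at least $N$. So $T_k$ is the punctured spectrum of $A^{(k)}$, and derivations give vector fields. The map $A^{(k)}\to\Gamma(T_k,\mathcal O)$ is injective for $k=1$, and then for all $k$ by flatness. By (2), a vector field as in Definition 1.4 maps the generators of $A^{(k)}$ into $tA^{(k)}$.

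2. The condition is necessary because the filtration is canonical. Conversely, the isomorphisms $A^{(k)}\to A'^{(k)}$ form a torsor under an algebraic group. Those which lift to level $l\ge k$ form a coset of a closed subgroup, and this descending chain of cosets stabilizes. Hence there is a compatible system of isomorphisms.

For $k\ge N$ the part of degree $0$ of $A^{(k)}$ is $(\mathbb C+\mathfrak a_N)/\mathfrak a_k$. So the completions of $\mathbb C+\mathfrak a_N$ and $\mathbb C+\mathfrak a'_N$ are isomorphic. Their normalizations are $\widehat{\mathcal O}_{X,0}$ and $\widehat{\mathcal O}_{X',0}$. ∎

**Proposition 2.2** *In an algebraic family, one number $N$ is admissible for all fibres of positive volume. For such $N$ the base has a finite partition into locally closed subsets on which the volume is constant and, if it is positive, so are $b$, $h$ and all $\delta_k$ with $k\ge1$. The algebras $A^{(1)}$ have generators and relations of bounded degree.*

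**Proof**: By noetherian induction we may replace the base $S$ by a smooth irreducible affine open subset. We may then assume that $\mathcal X$ is affine and that the fibres are smooth outside the section.

Take the log canonical model $\mathcal Y$ of $\mathcal X$ and form $\mathcal T$ as in (1). Apply generic smoothness to a log resolution and shrink $S$. Then $\mathcal T$ is flat over $S$ with normal fibres, and each $\mathcal Y_s$ is the log canonical model of $\mathcal X_s$, with the same coefficients $b_i$. So the volume and $b$ are constant, and $\mathcal T_s=T(\mathcal X_s)$ by Lemma 1.2.

In large degrees all higher cohomology of $\mathcal O_{\mathcal T}$ vanishes. By flatness it also vanishes on the fibres, and $H^0$ commutes with base change. This gives $N$. Any finite number of further degrees is handled by shrinking $S$. The algebras $A^{(k)}$ then form flat families, which gives the assertions about $h$ and $A^{(1)}$.

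Lift a homogeneous presentation of the family $A^{(1)}$, with variables $y$, compatibly to all $A^{(k)}$. Let $\mathcal N$ be the cokernel of the Jacobian matrix over $\varprojlim A^{(k)}$. The module $\bigoplus_kt^k\mathcal N/t^{k+1}\mathcal N$ is finitely generated over $\mathcal O_S[y,t]$. By generic freeness we may assume that all $\mathcal N/t^k\mathcal N$ are flat over $S$. By Lemma 2.1, $\delta_k$ is the dimension of the kernel of one graded piece of the Jacobian matrix modulo $t^{k-1}$. Its source, target and cokernel have constant dimension, so $\delta_k$ is constant. ∎

**Theorem 2.3** *Consider an algebraic family over a smooth curve $S$, with germs $X_s$ along the section, and let $0\in S$. Then $\operatorname{vol}(X_s)\le\operatorname{vol}(X_0)$ for $s$ near $0$.*

*If the volume is constant and positive, then $b$ is constant near $0$. If, moreover, $N$ is admissible for all fibres, the algebras $\mathcal O_{X_s}/\mathfrak a_j(X_s)$ form a flat family for each $j\ge N$.*

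**Proof**: After an étale base change and shrinking, $\mathcal X$ is affine, the singular points of the fibres form a set which is finite over $S$, and $\sigma(0)$ is the only one over $0$. The total space $\mathcal X$ is normal and Gorenstein. Let $\pi:\mathcal Y\to\mathcal X$ be the log canonical model of the pair $(\mathcal X,\mathcal X_0)$. Let $Y_0$ be the strict transform of $\mathcal X_0$ and $\mathcal E$ the reduced exceptional divisor. Then
$$K_{\mathcal Y}+\mathcal E+Y_0=\pi^*(K_{\mathcal X}+\mathcal X_0)-\mathcal P,\qquad \pi^*\mathcal X_0=Y_0+\sum m_iV_i .$$
Here $-\mathcal P$ is ample, the support of $\mathcal P$ is the whole exceptional locus, and the $V_i$ are the components of $\mathcal E$ over $\sigma(0)$. We may assume that $\mathcal Y_s$ is the log canonical model of $\mathcal X_s$ for $s\ne0$.

Let $\nu:Y_0^\nu\to Y_0$ be the normalization. An exceptional prime divisor of $Y_0^\nu\to X_0$ maps onto a component of $Y_0\cap\mathcal E$. At the generic point of such a component we have a two-dimensional lc pair whose reduced boundary has at least two branches. By the classification of these pairs ([Ko2], §3.3), it is formally a quotient
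$$(\mathbb A^2,\{xy=0\})/\mu_e,\qquad \mu_e\text{ acting freely outside the origin}.\tag{3}$$
So the different on $Y_0^\nu$ is the reduced exceptional divisor. By adjunction, $Y_0^\nu$ is the log canonical model of $X_0$, and its divisor $P$ is $\nu^*\mathcal P$.

The $1$-cycle $(-\mathcal P)^{n-1}\cdot\mathcal P$ has proper support over $S$, so its degree on all fibres is the same. For $s\neq0$ this gives
$$\sum_{x\in\mathcal X_s}\operatorname{vol}(\mathcal X_s,x)=\operatorname{vol}(X_0)-\sum_i m_i\,(-\mathcal P)^n\cdot V_i .\tag{4}$$
Each number $(-\mathcal P)^n\cdot V_i$ is positive. This proves the inequality.

Now let the volume be constant and positive. By (4) there are no $V_i$, and the fibres are lc outside the section. So $Y_0$ is the Cartier divisor $\pi^*\mathcal X_0$, and every component of $\mathcal E$ maps onto $\sigma(S)$ and meets $Y_0$. Since $Y_0$ is Cartier, $e=1$ in (3). Hence $\mathcal P$ and $\nu^*\mathcal P$ have the same set of coefficients, and $b$ is constant.

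Form $\mathcal T$ from $\mathcal Y$, $\mathcal P$ and $b$, and let $\mathcal T_0$ be its fibre over $0$. By Lemma 1.2 the pair $(\mathcal T,\mathcal T_0+\operatorname{div}t)$ is lc. So the normalization of $\mathcal T_0$, with the different plus $\operatorname{div}t$ as boundary, is lc. Where $t\neq0$, both $\mathcal T_0$ and $\mathcal T$ are smooth along $\mathcal T_0$. Removing $\operatorname{div}t$ from the boundary therefore leaves a klt pair. By inversion of adjunction $(\mathcal T,\mathcal T_0)$ is plt near $\mathcal T_0$, and so $\mathcal T_0$ is normal ([KM], 5.51). Then $Y_0=\mathcal T_0/\mathbb C^*$ is normal, and $\mathcal T_0=T(X_0)$ by part 1 of Lemma 1.2.

Let $j\ge N$, and let $s$ now denote a local parameter at $0$. The module $H^1(\mathcal T,\mathcal O)_j$ is finite over $\mathcal O_{\mathcal X}$, and its reduction modulo $s$ embeds into $H^1(\mathcal T_0,\mathcal O)_j=0$. So it vanishes near $\sigma(0)$. Hence the ideal $\mathfrak A_j=\Gamma(\mathcal T,\mathcal O)_j$ satisfies $\mathfrak A_j/s\mathfrak A_j=\mathfrak a_j(X_0)\subset\mathcal O_{X_0}$. Thus $\mathcal O_{\mathcal X}/\mathfrak A_j$ is flat at $0$ and has the required fibre. The same argument applies at the nearby points. ∎

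**Corollary 2.4** *In an algebraic family over $S$, the set where the volume equals $v>0$ is locally closed. On its seminormalization $S_v$, the invariants $b$ and $h$ are locally constant, and the ideals $\mathfrak a_j$, $j\ge N$, come from ideal sheaves whose quotients are locally free over $S_v$. The subsets of $S_v$ with given $(\delta_k)_{k\ge1}$ are locally closed.*

**Proof**: The invariants are constructible by Proposition 2.2, so their behaviour under specialization can be tested on smooth curves. By Theorem 2.3 the volume is upper semicontinuous, and $b$ and the colength $c$ of $\mathfrak a_j$ are locally constant on $S_v$.

The ideals $\mathfrak a_j$ define a constructible subset of the Grassmannian of rank $c$ quotients of $\mathcal O_{\mathcal X}/I_\sigma^c$, where $I_\sigma$ is the ideal of the section. This subset is closed, again by Theorem 2.3. It is proper and bijective over the seminormal variety $S_v$, hence it is the graph of a section.

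The $A^{(k)}$ now form flat families over $S_v$, so each $\delta_k$ is upper semicontinuous. Only finitely many sequences occur, and the last assertion follows. ∎

## 3 Moduli spaces of principal parts

A **stable pair** is a projective slc pair $(E,\Delta)$ with $K_E+\Delta$ ample. We need the following results ([Ko3], Chapters 2, 4 and 8, and [KP]). The stable pairs with given dimension and volume and with $r\Delta$ integral have a projective coarse moduli space $\mathcal K$. An isomorphism between the generic fibres of two stable families over a discrete valuation ring extends to the families.

Fix $b$, $N$, $h$ and an integer $M>N$, and put $r=M!$. Let
$$W=\bigoplus_{N\le j<M}W_j,\qquad\dim W_j=h(j),\qquad L=\prod GL(W_j).$$
The grading defines a central homomorphism $\mathbb C^*\to L$, whose cokernel we denote by $\bar L$. Let $V_i$ be the space of symmetric bilinear maps $W\times W\to W$ of degree $i$. For $\mu\in V_0$ put
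$$R(\mu)=\operatorname{Sym}W\big/\bigl(xy-\mu(x,y)\ \big|\ x,y\text{ homogeneous},\ \deg x+\deg y<M\bigr),$$
and let $C(\mu)$ be its punctured spectrum. Consider the set of those $\mu$ for which

1. $\dim R(\mu)_j=h(j)$ for all $j\ge N$,
2. $C(\mu)$ is connected, Gorenstein and slc, and $R(\mu)_j=\Gamma(C(\mu),\mathcal O)_j$ for all $j\ge N$,
3. $\omega_{C(\mu)}^{\,r}$ has a homogeneous generator of degree $-rb$.

This set is locally closed. Indeed, condition 1 defines a stratum over which the algebras form a flat family. On it condition 2 is open, by inversion of adjunction, semicontinuity of cohomology and Serre vanishing. The orders of all stabilizers of $\mathbb C^*$ divide $r$. So condition 3 says that a certain line bundle on $\operatorname{Proj}R(\mu)$ is trivial, and this is a locally closed condition ([Vi], Lemma 1.19).

Let $H$ be the seminormalization of this set. The $\bar L$-orbits on $H$ are the isomorphism classes of the graded algebras $R(\mu)$. If $X$ has the invariants $b$ and $h$, and $A^{(1)}$ has generators and relations in degrees less than $M$, then $A^{(1)}$ occurs in $H$, by Proposition 1.3 and (2).

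**Lemma 3.1** *For $\mu\in H$, the variety $E=\operatorname{Proj}R(\mu)$ carries a natural divisor $\Delta$ such that $(E,\Delta)$ is a stable pair and $r\Delta$ is integral. If $\theta$ is a generator as in condition 3, then canonically*
$$H^0\bigl(E,kr(K_E+\Delta)\bigr)=R(\mu)_{krb}\,\theta^k\qquad(k\ge1).\tag{5}$$
*The same holds for families over a smooth variety or a discrete valuation ring, and the pairs define a morphism $H\to\mathcal K$.*

**Proof**: For $g$ homogeneous of degree $e>0$, put $Z=\{g=1\}\subset C(\mu)$. Then $\mathbb C^*\times Z\to C(\mu)$ is étale, so $Z$ is Gorenstein and slc. The quotient $q:Z\to Z/\mu_e$ is an affine chart of $E$. Hence $E$ is $S_2$ and has at most nodes in codimension one.

Let $D$ be a prime divisor along which $E$ is generically smooth. If $Z$ has nodes over $D$, give $D$ the coefficient $1$. Otherwise give it the coefficient $1-1/e_D$, where $e_D$ is the ramification index. This defines $\Delta$, and $K_Z=q^*(K_E+\Delta)$. So $(E,\Delta)$ is slc, by [KM], 5.20, applied to the normalizations.

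Contraction with the Euler vector field identifies the invariant sections of $\omega_{C(\mu)}^{kr}$ with the sections of $kr(K_E+\Delta)$. This gives (5) and the ampleness.

Over a smooth base the same construction applies to the total spaces. The pair consisting of $Z$ and the preimage of a normal crossing divisor of the base is slc, and this property descends to $(E,\Delta)$. It characterizes locally stable families ([Ko3], 4.54). The formula $K_Z=q^*(K_E+\Delta)$ restricts to the fibres, so these are the pairs defined above. We obtain a morphism from a resolution of $H$ to $\mathcal K$. It descends to $H$ by seminormality. ∎

**Theorem 3.2** *The group $\bar L$ acts properly on $H$. The geometric quotient $H/\bar L$ exists and is quasiprojective.*

**Proof**: We use the valuative criterion. Let $R$ and $R'$ be two families over a discrete valuation ring with fraction field $K$, and identify their generic fibres by a given graded isomorphism. We must show that $R=R'$ after a finite extension of $K$ and after applying an element of $K^*$ through the grading.

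The two families of stable pairs have the same generic fibre, so they coincide. The line bundle in condition 3 is trivial on both fibres, hence trivial. So there are relative generators $\theta$ and $\theta'$. They differ by an invariant unit on the generic fibre, that is by some $c\in K^*$. Applying an $rb$-th root of $c$ through the grading, we may assume $\theta=\theta'$. Then $R_{krb}=R'_{krb}$ for all $k$, by (5).

The special fibre of $R'$ is reduced. Hence a homogeneous element of $R'\otimes K$ lies in $R'$ as soon as one of its powers does. This gives $R\subset R'$, and by symmetry $R=R'$.

By [Ko1] and [KeM] the quotient exists as a separated algebraic space of finite type. It maps to $\mathcal K$. By Zariski's main theorem it suffices to show that this map has finite fibres.

Fix $(E,\Delta)$. By (5), the quotient $C_0=C(\mu)/\mu_{rb}$ is the $\mathbb C^*$-bundle of $r(K_E+\Delta)$. The finite map $C(\mu)\to C_0$ has degree at most $rb$. By purity of the branch locus it is étale outside the preimage of $\operatorname{Sing}E\cup\operatorname{Supp}\Delta$. Fundamental groups of varieties are finitely generated, so there are only finitely many possibilities for the normalization of $C(\mu)$ over $C_0$.

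The variety $C(\mu)$ is determined by its normalization, the conductor divisor and an involution on the normalization of that divisor ([Ko2], 5.3). The conductor lies over $\operatorname{Sing}E\cup\operatorname{Supp}\Delta$, and the involution commutes with a finite map to $C_0$. This leaves finitely many choices. Finally, the $\mathbb C^*$-action on $C(\mu)$ is determined by that on $C_0$, and $C(\mu)$ with its action determines $R(\mu)$. ∎

We call $A^{(k)}$ **trivial** if it is isomorphic to $A^{(1)}\otimes\mathbb C[t]/(t^k)$.

**Corollary 3.3** *A singularity of positive volume is quasihomogeneous if and only if all $A^{(k)}$ are trivial.*

**Proof**: Suppose that all $A^{(k)}$ are trivial. The proof of Lemma 2.1 shows that $\widehat{\mathcal O}_{X,0}$ is the completed normalization of the graded algebra $A^{(1)}$.

Conversely, a $\mathbb C^*$-action on $X$ with positive weights preserves the $\mathfrak a_j$ and acts on $A^{(1)}$. The stabilizers of $\bar L$ on $H$ are finite by Theorem 3.2. So this action has the single weight $cj$ on $R_j$ for $j\ge N$, with a constant $c>0$. Its weight spaces split the filtration of $\mathfrak a_N$ compatibly with products. ∎

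## 4 Moduli spaces with respect to contact equivalence

We keep the notation of §3 and fix $m\ge1$. Let $U\subset GL(W)$ be the unipotent group of those $u$ for which $u-1$ raises degrees, and put $G=U\rtimes L$. Let $U_k\subset U$ be the subgroup where $u-1$ raises degrees by at least $k$. The group $G$ acts linearly on
$$V=V_0\oplus\dots\oplus V_{m-1},$$
regarded as the quotient of $\bigoplus_{i\ge0}V_i$ by the terms of degree at least $m$. We have $(u-1)V_{\ge k}\subset V_{>k}$ for $u\in U$, and $\mathbb C^*$ acts on $V_k$ with weight $k$.

Let $X$ have the invariants $b$ and $h$, and suppose that $A^{(1)}$ has generators and relations in degrees at most $M-m$. A filtered linear isomorphism $\mathfrak a_N/\mathfrak a_M\cong W$ turns the multiplication into a point $\mu=\sum\mu_i\in V$. We call it a **table** of $X$. It is well defined up to $G$.

**Lemma 4.1** *Let $1\le k\le m$.*

1. *The tables of $X$ and $X'$ lie in one $G$-orbit modulo $V_{\ge k}$ if and only if $A^{(k)}\cong A'^{(k)}$. The $U$-orbit of a table meets $V_0$ if and only if $A^{(m)}$ is trivial.*
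2. *The stabilizer in $U$ of a table modulo $V_{\ge k}$ has dimension $\delta_k(X)+\dim U_k$.*

**Proof**: The quotient of $A^{(k)}$ by the ideal generated by the elements of degree at least $M$ is $(\mathbb C\oplus W)\otimes\mathbb C[t]/(t^k)$, with multiplication $\sum t^i\mu_i$. The graded $\mathbb C[t]$-linear automorphisms of $W\otimes\mathbb C[t]/(t^k)$ form the group $G/U_k$.

The ideal vanishes in degrees at most $M-k$. By flatness, $A^{(k)}$ has its generators and relations in these degrees. So the graded homomorphisms and derivations of degree $0$ are the same for the algebras and for their quotients. Both assertions follow, the second by Lemma 2.1. ∎

**Proposition 4.2** *Let $Z\subset V$ be a $G$-invariant locally closed subvariety such that, for each $k$, the $U$-orbits of its points in $V/V_{\ge k}$ have constant dimension. Let $Z^\circ\subset Z$ consist of the points whose $U$-orbit does not meet $V_0$.*

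*Then $Z^\circ$ is open in $Z$. There is a variety $Q^\circ$ over $V_0$, with an $\bar L$-action and an $\bar L$-linearized ample line bundle, and there is an $L$-equivariant morphism $Z^\circ\to Q^\circ$ over $V_0$ whose fibres are the orbits of $U\rtimes\mathbb C^*$.*

**Proof**: For $x\in Z$ and $1\le k<m$ put
$$\mathfrak u_k(x)=\{\xi\in\operatorname{Lie}U\mid\xi x\in V_{\ge k}\},\qquad I_k(x)=\{(\xi x)_k\mid\xi\in\mathfrak u_k(x)\}\subset V_k .$$
By hypothesis these spaces form vector bundles on $Z$. We have $I_k(ux)=I_k(x)$ for $u\in U$, and $I_k(gx)=gI_k(x)$ for $g\in L$. The stabilizer of $x$ modulo $V_{\ge k}$ is $\exp\mathfrak u_k(x)$, and for $\xi\in\mathfrak u_k(x)$,
$$\exp(\xi)x\equiv x+\xi x\pmod{V_{>k}}.\tag{6}$$

Choose subspaces $D_k\subset V_k$ of dimension complementary to that of the $I_k(x)$, and put $D=\bigoplus D_k$. Let $Z_D$ be the open set where $I_k(x)\oplus D_k=V_k$ for all $k$. By (6) we can move $x\in Z_D$, for $k=1,2,\dots$ in turn, until its $k$-th component lies in $D_k$. Locally on $Z_D$, the elements $\xi$ used for this can be chosen to depend regularly on $x$.

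Two points of $Q_D=Z_D\cap(V_0\oplus D)$ in one $U$-orbit are equal, because the first nonzero component of their difference would lie in $I_k\cap D_k$. We thus have a regular retraction $Z_D\to Q_D$ whose fibres are the $U$-orbits. These retractions glue the $Q_D$ to a quotient $Q$ of $Z$, on which $L$ acts. Any two points lie in a common chart $Q_D$, so $Q$ is separated. An orbit meets $V_0$ if and only if its point in $Q_D$ lies in $V_0$. Hence $Z^\circ$ is the preimage of an open set $Q'\subset Q$.

The line bundle $\mathcal L=\bigotimes_k\det(V_k/I_k)$ on $Q$ is $L$-linearized. Each $D$ defines a section $s_D$ which is nonzero exactly on $Q_D$. Its $\mathbb C^*$-weight does not depend on $D$.

The set $Q_D\cap Q'$ is $\mathbb C^*$-invariant, locally closed in $V_0\oplus D$ and disjoint from $V_0$. It is therefore covered by affine open sets $\{\varphi\ne0\}$, with $\varphi$ a homogeneous polynomial of nonzero weight. All these weights have the same sign. Choose finitely many pairs $(D,\varphi)$ which cover $Q'$, and pass to powers so that all $\varphi$ have the same weight. For large $a$ the sections $\varphi s_D^a$ extend to $Q$ and vanish outside $Q_D$. They all have the same weight, and their nonvanishing loci are affine and cover $Q'$.

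After passing to a further power and twisting by a power of the character $\det$ of $L$, these sections are $\mathbb C^*$-invariant. The stabilizers of $\mathbb C^*$ on $Q'$ are finite. By [MFK], Theorem 1.10, the geometric quotient $Q^\circ=Q'/\mathbb C^*$ exists, and a power of the twisted bundle descends to an ample, $\bar L$-linearized bundle. ∎

**Proposition 4.3** *In an algebraic family, the set of points of type $(v,\delta)$ is locally closed. On its seminormalization $\Sigma$ there is a morphism $\Phi:\Sigma\to B$ to a quasiprojective variety such that*
$$\Phi(s)=\Phi(s')\iff X_s\cong X_{s'} .$$

**Proof**: Let $\Sigma_1$ be the seminormalized stratum on which $v$ and all $\delta_k$, $k\ge1$, have the given values (Corollary 2.4). The isomorphism invariants $b$ and $h$ are locally constant on it, so we may assume that they are constant.

Given $m$, choose $M$ large enough for all fibres (Proposition 2.2). Let $Z\subset V$ be the set of those $\mu$ for which $\mu_0$ satisfies conditions 1–3 of §3 and the stabilizers have the dimensions prescribed by Lemma 4.1. Proposition 4.2 applies to $Z$. By Corollary 2.4, tables can be chosen locally on $\Sigma_1$ as morphisms to $Z$.

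It follows that the set where $A^{(m)}$ is trivial is closed in $\Sigma_1$. These sets decrease with $m$, so they stabilize. By Corollary 3.3 their limit is the set where $\delta_0=1$. This proves the first assertion.

If $\delta_0=1$, then $A^{(1)}$ determines the singularity, by Lemma 2.1 and Corollary 3.3. In this case we take $B=H/\bar L$.

Let $\delta_0=0$ and let $m$ be large. Then the tables lie in $Z^\circ$, and they give local morphisms from $\Sigma$ to $Q^\circ\times_{V_0}H$. By Theorem 3.2, all points of $H$ are properly stable for the pull back of an ample bundle on $H/\bar L$ ([MFK], Proposition 0.7 and Converse 1.13). The scheme $Q^\circ\times_{V_0}H$ has a linearized bundle which is ample over $H$. By [MFK], Proposition 2.18, all its points are properly stable for a suitable linearization. So it has a quasiprojective geometric quotient by $\bar L$, whose reduction we call $B_m$.

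The local morphisms glue to $\Phi_m:\Sigma\to B_m$. By Lemma 4.1, $\Phi_m(s)=\Phi_m(s')$ if and only if the algebras $A^{(m)}$ of $X_s$ and $X_{s'}$ are isomorphic. These conditions define a decreasing sequence of closed subsets of $\Sigma\times\Sigma$. It stabilizes, and by Lemma 2.1 its limit is the isomorphism relation. We take $\Phi=\Phi_m$ with $m$ large. ∎

A priori the image of $\Phi$ is only constructible, since a table need not come from a singularity. The next lemma supplies the structure of a variety.

**Lemma 4.4** *Let $\Phi:\Sigma\to B$ be a quasifinite morphism from a seminormal variety to a quasiprojective variety. Suppose that $\Phi^{-1}\Phi(O)$ is open for every open $O\subset\Sigma$, in the classical topology.*

*Then the set $\Phi(\Sigma)$, with the quotient topology, is the space of points of a seminormal quasiprojective variety $\mathcal M_\Sigma$. The map $\Sigma\to\mathcal M_\Sigma$ is an open morphism. Every algebraic or holomorphic map on $\Sigma$ which is constant on the fibres of $\Phi$ descends to $\mathcal M_\Sigma$.*

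**Proof**: Let $z\in\Sigma$. By Zariski's main theorem there are an étale morphism $B'\to B$ and an open set $\Sigma'\subset\Sigma\times_BB'$ which contains a point over $z$ and is finite over $B'$. Let $D$ be the seminormalization of its image in $B'$. Then $\Sigma'\to D$ is finite and surjective.

The induced map $D\to\Phi(\Sigma)$ is continuous. It is open because $\Sigma'\to\Sigma\to\Phi(\Sigma)$ is open. It is locally injective because $B'\to B$ is. So it is a local homeomorphism.

Choose finitely many $\Sigma'$ whose images cover $\Sigma$, and let $\mathcal D$ be the disjoint union of the corresponding $D$. The two projections $(\mathcal D\times_B\mathcal D)_{\rm red}\to\mathcal D$ are holomorphic local homeomorphisms onto a weakly normal space, hence étale. The quotient by this closed étale equivalence relation is a separated seminormal algebraic space $\mathcal M_\Sigma$ of finite type. It maps injectively to $B$, so it is a quasiprojective variety.

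The maps $\Sigma'\to D$ glue to the morphism $\Sigma\to\mathcal M_\Sigma$. They are finite and surjective, so the last assertion follows from seminormality. ∎

**Proof** (of Theorem 1.5): Let $X$ be of type $(v,\delta)$. It has a semiuniversal deformation [Gr], which has an algebraic representative $p:(\mathcal X,x)\to(S,0)$ [El]. For $z\in\mathcal X$ let $X_z$ be the germ at $z$ of the fibre through $z$. Versality is an open condition [Ar2]. After shrinking, all fibres are Gorenstein with isolated singularities, and $(\mathcal X,z)\to(S,p(z))$ is a versal deformation of $X_z$ for every $z$.

The germs $X_z$ form an algebraic family over $\mathcal X_{\rm red}$, with the diagonal as section. Let $\Sigma_X$ be its seminormalized stratum of type $(v,\delta)$, and let $\Phi$ be as in Proposition 4.3.

The point $x$ is isolated in its fibre of $\Phi$. Indeed, consider an analytic arc through $x$ in this fibre. The family along the arc has isomorphic fibres, so it is trivial by [HM]. The image of the arc in $S$ is then constant. Otherwise its first nonzero Taylor coefficient would be a nonzero element of $T^1_X$, and this would obstruct triviality, because automorphisms of trivial infinitesimal deformations are exponentials of vector fields and extend to all orders. So the arc lies in the singular locus of $\mathcal X_0$, and it is constant. After shrinking $\mathcal X$, all isomorphism classes in $\Sigma_X$ are therefore finite.

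Let $\Sigma$ be a finite disjoint union of such varieties $\Sigma_X$. Proposition 4.3 gives a quasifinite morphism $\Phi$ on $\Sigma$. Suppose $X_{z'}\cong X_z$. By versality there is a holomorphic germ $(\mathcal X',z')\to(\mathcal X,z)$ which is an isomorphism on the fibres. It preserves types. Hence the saturation of an open subset of $\Sigma$ is open, and Lemma 4.4 gives a quasiprojective variety $\mathcal M_\Sigma$.

If $\Sigma'$ is obtained from $\Sigma$ by adding further pieces, the morphism $\mathcal M_\Sigma\to\mathcal M_{\Sigma'}$ is a homeomorphism onto a subset which is constructible and classically open. This subset is Zariski open, and by seminormality the morphism is an open embedding. We define
$$\mathcal M_{v,\delta}=\bigcup_\Sigma\mathcal M_\Sigma .$$
Its closed points are the isomorphism classes of singularities of type $(v,\delta)$. Any two of them lie in one $\mathcal M_\Sigma$, so the scheme is separated.

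A family of type $(v,\delta)$ over a weakly normal space $S'$ defines a map of sets $S'\to\mathcal M_{v,\delta}$. Locally the family is induced from some $\mathcal X\to S$. Its section then gives a holomorphic map to $\mathcal X$, which lifts to $\Sigma_X$. So $S'\to\mathcal M_{v,\delta}$ is holomorphic, and we obtain the natural transformation.

Any other natural transformation, applied to the families over the $\Sigma$, gives holomorphic maps which are constant on isomorphism classes. By Lemma 4.4 they descend uniquely to $\mathcal M_{v,\delta}$. This proves 1.

The first sentence of 2 follows from Propositions 2.2 and 4.3. Let $\Sigma_0$ be the seminormalized stratum of type $(v,\delta)$ of an algebraic family. The preimage of $\mathcal M_\Sigma$ in $\Sigma_0$ is classically open by 1. It is constructible, by Proposition 4.3 applied to $\Sigma\sqcup\Sigma_0$. So it is Zariski open. These preimages form a directed cover of $\Sigma_0$, hence one of them is all of $\Sigma_0$. This proves 2.

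To be a complete intersection with Tjurina number at most $\tau$ is an open condition on each $\Sigma$, hence on $\mathcal M_{v,\delta}$. The embedding dimension and the order of determinacy of such singularities are bounded in terms of $n$ and $\tau$. So they all occur in one algebraic family, and 3 follows from 2. ∎

**Example** ($x^3+y^3+z^7$, continued): Consider
$$f=x^3+y^3+z^7+t_1xz^5+t_2yz^5+t_3xyz^3+t_4xyz^4+t_5xyz^5,\qquad c=2t_3-\tfrac{10}7t_1t_2 .$$
By [GHP], Example 3.4, the image of $\mathfrak mf$ in the Milnor algebra is spanned by $c\,xyz^4+5t_4\,xyz^5$ and by $t_i\,xyz^5$ for $i=1,2,3$. By Proposition 1.6 there are four types:

1. $c\ne0$;
2. $c=0$ and $(t_1,t_2,t_3,t_4)\ne0$;
3. $t_1=\dots=t_4=0$ and $t_5\ne0$;
4. $t_1=\dots=t_5=0$.

The Hilbert function of the Tjurina algebra gives five strata, because it divides the second type in two. It is observed in [GHP] that the union of these two strata still has a geometric quotient. Theorem 1.5 accounts for this, since the union is a single type.

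**Remark 4.5**

1. Separatedness has the following consequence. If two families of the same constant type over a disc have isomorphic fibres at a sequence of points converging to $0$, then all their corresponding fibres are isomorphic.

2. The volume controls the principal part, and $\delta$ controls the action of $U\rtimes\mathbb C^*$. An invariant such as $\delta$ is to be expected: already for semiquasihomogeneous singularities, fixing the Tjurina number alone does not give separated orbit spaces ([LP], [GHP]). We do not decide the question in [GHP] whether the stratum of minimal Tjurina number has a geometric quotient.

3. The theorem says nothing about log canonical singularities, which for $n\ge3$ include many hypersurface singularities of small multiplicity. Their log canonical model is trivial and yields no filtration. We have also not defined a scheme structure on the moduli space which is adapted to non-reduced base spaces.

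## References

[AH] D. Abramovich, B. Hassett: Stable varieties with a twist. In: Classification of algebraic varieties, EMS (2011).

[Ar1] M. Artin: Algebraic approximation of structures over complete local rings. Publ. Math. IHÉS 36 (1969).

[Ar2] M. Artin: Versal deformations and algebraic stacks. Invent. Math. 27 (1974).

[BDHK] G. Bérczi, B. Doran, T. Hawes, F. Kirwan: Geometric invariant theory for graded unipotent groups and applications. J. Topol. 11 (2018).

[BFF] S. Boucksom, T. de Fernex, C. Favre: The volume of an isolated singularity. Duke Math. J. 161 (2012).

[CG] L. Corwin, F. Greenleaf: Representations of nilpotent Lie groups and their applications, Part I. Cambridge (1990).

[El] R. Elkik: Solutions d'équations à coefficients dans un anneau hensélien. Ann. Sci. ÉNS 6 (1973).

[GHP] G.-M. Greuel, C. Hertling, G. Pfister: Moduli spaces of semiquasihomogeneous singularities with fixed principal part. arXiv:alg-geom/9503013.

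[GP] G.-M. Greuel, G. Pfister: Geometric quotients of unipotent group actions. Proc. London Math. Soc. 67 (1993).

[Gr] H. Grauert: Über die Deformation isolierter Singularitäten analytischer Mengen. Invent. Math. 15 (1972).

[GT] S. Greco, C. Traverso: On seminormal schemes. Compositio Math. 40 (1980).

[He] C. Hertling: Frobenius manifolds and moduli spaces for singularities. Cambridge (2002).

[HH] A. Hefez, M. E. Hernandes: The analytic classification of plane branches. Bull. London Math. Soc. 43 (2011).

[HM] H. Hauser, G. Müller: The trivial locus of an analytic map germ. Ann. Inst. Fourier 39 (1989).

[Is] S. Ishii: Small deformations of normal singularities. Math. Ann. 275 (1986).

[KeM] S. Keel, S. Mori: Quotients by groupoids. Ann. of Math. 145 (1997).

[KM] J. Kollár, S. Mori: Birational geometry of algebraic varieties. Cambridge (1998).

[Ko1] J. Kollár: Quotient spaces modulo algebraic groups. Ann. of Math. 145 (1997).

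[Ko2] J. Kollár: Singularities of the minimal model program. Cambridge (2013).

[Ko3] J. Kollár: Families of varieties of general type. Cambridge (2023).

[KP] S. Kovács, Zs. Patakfalvi: Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension. J. Amer. Math. Soc. 30 (2017).

[LP] O. A. Laudal, G. Pfister: Local moduli and singularities. Lecture Notes in Math. 1310 (1988).

[LX] C. Li, C. Xu: Stability of valuations and Kollár components. J. Eur. Math. Soc. 22 (2020).

[MFK] D. Mumford, J. Fogarty, F. Kirwan: Geometric invariant theory. Third edition, Springer (1994).

[Mo] J. Moraga: Extracting non-canonical places. arXiv:1911.00991.

[Ok] T. Okuma: Simultaneous good resolutions of deformations of Gorenstein surface singularities. Internat. J. Math. 12 (2001).

[OX] Y. Odaka, C. Xu: Log-canonical models of singular pairs and its applications. Math. Res. Lett. 19 (2012).

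[Vi] E. Viehweg: Quasi-projective moduli for polarized manifolds. Springer (1995).

[Wa] J. Wahl: A characteristic number for links of surface singularities. J. Amer. Math. Soc. 3 (1990).

[Zh] Y. Zhang: On the volume of isolated singularities. arXiv:1301.6121.
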